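# Graph potentials and the mirror of the moduli space of rank two bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\geq2$ we extend a graph potential of Belmans–Galkin–Mukhopadhyay to a function with compact critical locus on a smooth quasi-projective Calabi–Yau variety of dimension $3g-3$. Its Gauss–Manin connection is the full small quantum connection of the moduli space of rank two bundles with fixed odd determinant, odd cohomology included, and its irregular Hodge numbers are the rotated Hodge numbers of that space. The proof lifts the graph potential field theory to sheaves. We also show that the invariant part of the quantum connection is irreducible.

## 1 Introduction

In this paper we construct a mirror to the moduli space $M=\mathrm M_C(2,\mathcal L)$ of stable rank two bundles with fixed odd determinant on a curve of genus $g\geq 2$. This is a Fano manifold of dimension $n=3g-3$.

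Belmans, Galkin and Mukhopadhyay [BGM1] attached Laurent polynomials to trivalent graphs, and predicted that they are torus charts of a cluster-like mirror to $M$. No single chart can be the mirror. A torus has no twisted cohomology above the middle degree, whereas $M$ has Hodge numbers on both sides of the diagonal. Our main result supplies the missing strata, and proves mirror symmetry for the resulting space at the level of connections and Hodge numbers.

### 1.1 Graph potentials

The vertex potential, and its value on a vertex carrying a loop, are
$$\mathbf Y(a,b,c)=\frac a{bc}+\frac b{ac}+\frac c{ab}+abc,\qquad W_1(x,p)=\mathbf Y(x,\sqrt p,\sqrt p)=\frac2x+x\Big(p+\frac1p\Big).$$
All graph potentials of given genus and parity are related by mutations [BGM1]. We use a caterpillar tree with a loop at each of its $g$ leaves, the last of which is colored. With $x_1=a_1$ its potential is
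$$W=\sum_{j=1}^{g-1}W_1(a_j,p_j)+\sum_{j=2}^{g-1}\mathbf Y(x_{j-1},a_j,x_j)+W_1(x_{g-1}^{-1},p_g).\tag{1.1}$$
It is a function on a torus $T$ of dimension $n$, with logarithmic volume form $\omega$. The following is the main theorem of [BGM2].

**Theorem 1.1** (Belmans–Galkin–Mukhopadhyay). *The quantum period of $M$, i.e. the component in $\mathrm H^0(M)$ of its small $J$-function, is the constant term of $\exp(tW)$.*

**Two connections.** The *quantum connection* $Q(M)$ is $\mathrm H^\bullet(M,\mathbb C)[t^{\pm1}]$ with $\nabla=\mathrm d+(\mathrm c_1\star)\,\mathrm dt/t$, where curves of degree $d$ have weight $t^{2d}$. It is the sum of the connections $Q(M)_j$ on $\bigoplus_{q-p=j}\mathrm H^{p,q}(M)$. We write $Q_g$ for its $\mathrm{Sp}(2g,\mathbb Z)$-invariant part, of rank $\binom{g+2}3$, and $Q_1$ for the trivial connection.

For a function $f$ on a smooth variety $Y$, the *Gauss–Manin connection* $\mathrm H^i(Y,f)$ has fiber $\mathbb H^i(Y,(\Omega^\bullet,\mathrm d+t\,\mathrm df))$ at $t\neq0$.

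### 1.2 Overview of the results

**Theorem A.** *For every $g\geq2$ there is a smooth quasi-projective variety $Y$, containing $T$ as a dense open subset, such that:*

1. *$W$ extends to a regular function $f$, and $\omega$ to a nowhere vanishing form;*
2. *the critical locus of $f$ is compact;*
3. *$\mathrm H^i_{\mathrm c}(Y,f)\to\mathrm H^i(Y,f)$ is an isomorphism, and $\mathrm Rf_!$ commutes with taking vanishing cycles of the constant sheaf.*

**Theorem B.** *For all $j$ there is an isomorphism of connections*
$$\mathrm H^{n+j}(Y,f)\cong Q(M)_j.$$
*Moreover the irregular Hodge filtration satisfies $\dim\mathrm{gr}^q_F\mathrm H^{n+q-p}(Y,f)=\mathrm h^{p,q}(M)$.*

The second statement is the rotation of Hodge numbers predicted by Katzarkov–Kontsevich–Pantev [KKP].

To obtain $Y$ we let each edge variable range over a stack of double cosets in $\mathrm{SL}_2$, so that a vertex becomes matrix multiplication. Sheaves on this stack replace the Hilbert space of [BGM1], and adding a handle becomes a self-adjoint functor. This decomposes $\mathrm H^\bullet(Y,f)$ into pieces of the expected ranks. The next result lets us recognize each piece from a single period.

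**Theorem C.** *The connection $Q_g$ is irreducible. In particular, the minimal differential equation of the quantum period of $M$ has order $\binom{g+2}3$.*

Theorem 1.1 is used only in the last step of the proof of Theorem B.

### 1.3 Comparison to earlier work

For $g=2$ the variety $M$ is a Fano threefold, and a mirror with the predicted Hodge numbers is known [CP]. For $g\geq3$ the closest results are Theorem 1.1 and the comparison in [BGM3] of critical values on a torus chart with Muñoz's eigenvalues [Mu]. Theorem B is the analogue for $M$ of the theorems of Marsh–Rietsch and Lam–Templier for Grassmannians [MR, LT].

The first three terms of $\mathbf Y$ form the Goncharov–Shen potential for $\mathrm{SL}_2$, and our charts are modeled on their spaces of decorated local systems [GS]. The symmetry in Lemma 3.4 is the classical limit of the fact that $\exp(t\mathbf Y)$ is a multiplication kernel for the Mathieu operator, cf. [KO]. The use of Whittaker and Toda structures for mirrors of gauge theories goes back to Teleman [Te].

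Unlike the models of [KKP], our function $f$ is not proper; Theorem A(2) and (3) take the place of properness. We do not prove homological mirror symmetry.

## 2 The Landau–Ginzburg model

### 2.1 Edges, vertices and loops

Let $G=\mathrm{SL}_2$ and let $U=\{u(k)\}$ be its upper unipotent subgroup. For $m\in G$ let $c(m)$ be the lower left entry, $z(m)$ the upper left entry, and $\chi(m)=\operatorname{tr}(m)/c(m)$. Let $\iota$ be the anti-automorphism exchanging the diagonal entries. It fixes $U$, $c$ and $\chi$. Writing $c_i=c(m_i)$ we have
$$\chi(u(k)mu(k'))=\chi(m)+k+k',\tag{2.1}$$
$$\chi(m_1)+\chi(m_2)-\chi(m_3)=\mathbf Y(c_1,c_2,c_3)-c_1c_2c_3\qquad\text{if }m_3=m_1m_2.\tag{2.2}$$
By (2.1) it suffices to check (2.2) when $m_1u(-k)$ and $m_2$ are antidiagonal, in which case $c_3=kc_1c_2$.

**Edges.** The locus $c\neq0$ in $[U\backslash G/U]$ is $\mathbb G_{\mathrm m}$. Let $B$ be the union of two copies $B_\pm$ of this stack, glued along $\mathbb G_{\mathrm m}$ with coordinate $x=c^{\pm1}$.

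The lower triangular matrices, with coordinates $(c,z)\in\mathbb A^1\times\mathbb G_{\mathrm m}$, give smooth atlases $N_\pm\to B_\pm$. A subscript $N$ denotes pullback to $N=N_+\sqcup N_-$. We write $o\in N_+$ for the identity matrix, and $\tau_\pm\in N_-$ for the matrices $\pm1$.

**Lemma 2.1.** *Two maps from a smooth variety to $[U\backslash G/U]$ with the same nonzero function $c$, and the same function $z$ on the divisor $c=0$, are uniquely isomorphic.*

*Proof.* The diagonal entries of local lifts $m,m'$ differ by $kc$ and $k'c$ for unique regular functions $k,k'$. Then $m'=u(k)mu(k')$. ∎

**Construction 2.2** (vertices). For signs $\epsilon_1,\epsilon_2$ let $V_{\epsilon_1\epsilon_2}$ be the quotient by $U^3$ of the variety of triples satisfying, respectively,
$$V_{++}\colon m_3=m_1m_2,\quad V_{-+}\colon m_3=m_1\iota(m_2),\quad V_{+-}\colon m_3=\iota(m_2)m_1,\quad V_{--}\colon m_3=m_2m_1.$$
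Here $U^3$ acts on the left, in the middle and on the right of the product. Put $(c_1,c_2,c_3)=(x^{\epsilon_1},a^{\epsilon_2},y^{\epsilon_1\epsilon_2})$.

Each chart is the stack of three nonzero vectors in $\mathbb C^2$ modulo $G$, and the $c_i$ are their determinants. So the locus where two given $c_i$ are invertible is $\mathbb A^1\times\mathbb G_{\mathrm m}^2$. We glue the charts along these loci, using $x,a,y$, to a stack $V$.

In a product $m''=mm'$ we have $z=c'/c''$ if $c=0$, $z'=c''/c$ if $c'=0$, and $z''=-c'/c$ if $c''=0$. Hence both charts containing a boundary divisor give it the same function $z$:

| divisor | $x=0$ | $x=\infty$ | $a=0$ | $a=\infty$ | $y=0$ | $y=\infty$ |
|---|---|---|---|---|---|---|
| $z$ | $a/y$ | $ay$ | $y/x$ | $1/(xy)$ | $-a/x$ | $-ax$ |

By Lemma 2.1 the $m_i$ define maps $q_i\colon V\to B$. The map $(q_1,q_2)$ is smooth of relative dimension one, and $q_3^{-1}(B_\epsilon)$ is covered by the two charts with $\epsilon_1\epsilon_2=\epsilon$.

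**Construction 2.3** (loops). We enlarge the torus with coordinates $(x,p)$ to a stack $E$ over $B$. Over $B_-$ we take $E_-=N_-$, with $z=p$. Over $B_+$ we take two copies of
$$E_+=\big[\{(\eta,\rho,b):(\rho,b)\neq0\}/\pm U\big],\qquad m=\begin{pmatrix}1+\eta\rho b&-\eta\rho^2\\ \eta b^2&1-\eta\rho b\end{pmatrix},$$
with $x=\eta b^2$ and $p=b^{\pm2}$. The group $\pm U$ acts on the column vector $(\rho,b)$, and so conjugates $m$. On $b\ne0$ both copies are $\mathbb A^1_x\times\mathbb G_{\mathrm m}$, and they glue by Lemma 2.1.

### 2.2 Gluing

**Definition 2.4.** A *model* is a smooth stack $\mathcal X$, representable and separated over $B$ and smooth over $B_-$, together with a dense torus and a Laurent polynomial $W_{\mathcal X}$ on it. Over each $B_\pm$ we require that $c\,\omega$ generates the canonical bundle, and that $W_{\mathcal X}-\chi$ is regular on $\mathcal X\times_{B_\pm}G$.

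The stack $E$ is a model. On $E_-$ and $E_+$ the function $W_1-\chi$ equals $2c$ and $\eta(1+b^4)$ respectively, and $c\,\omega$ is induced by $\mathrm dc\,\mathrm dz/z$ and $\mathrm d\eta\,\mathrm d\rho\,\mathrm db$, up to constants.

**Lemma 2.5.** *If $\mathcal X$ is a model, then so is $\mathcal X*E=V\times_{B\times B}(\mathcal X\times E)$, with the map $q_3$ and the potential $W_{\mathcal X}(x)+W_1(a)-\mathbf Y(x,a,y)$.*

*Proof.* Smoothness and density of the torus follow from the smoothness of $(q_1,q_2)$. Over $B_-$ one of the two factors of $m_3$ ranges smoothly over $G$, hence so does $m_3$. By (2.2) the new potential minus $\chi(m_3)$ is the regular function
$$(W_{\mathcal X}-\chi(m_1))+(W_1-\chi(m_2))-c_1c_2c_3.\tag{2.3}$$
Haar measure trivializes the canonical bundles of $B_\pm$ and of the charts of $V$ by $c\,\mathrm dc$ and $\mathrm dc_1\mathrm dc_2\mathrm dc_3$. So that of the fiber product is generated by $(c_1c_2c_3)(c_1c_2)(c_1c_2)^{-2}\omega=c_3\,\omega$. ∎

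Let $E_1=E$ and $E_g=E_{g-1}*E$, with potential $W_g$. It has dimension $3g-1$.

**Construction 2.6.** Let $Y^\pm\subset E_g$ be the preimage of the closed substack $[\tau_\pm/U]\subset B$. The stabilizer of $\tau_\pm$ consists of the pairs $(u(k),u(-k))$, so $W_g-\chi$ descends to a function $f$ on $Y^\pm$. We set $Y=Y^\epsilon$ with $\epsilon=(-1)^{g-1}$.

**Proposition 2.7.** *The $Y^\pm$ are smooth quasi-projective varieties, and Theorem A(1) holds.*

*Proof.* Over $[\tau_\epsilon/U]$ the matrices $m_1$ and $m_2$ determine each other. This defines an automorphism of $B$ which extends $x\mapsto-\epsilon/x$ and exchanges $B_+$ with $B_-$. Using it we have $Y^\epsilon=E_{g-1}\times_BE$.

At every point one of the two factors is smooth over $B$. Hence $Y^\epsilon$ is smooth, its torus is dense, and its canonical bundle is generated by $c\cdot c\cdot c^{-2}\omega=\omega$. By (2.3) we have $f=W_{g-1}(x)+W_1(-\epsilon/x)$. As $\mathbf Y$ is odd in each variable, for $\epsilon=(-1)^{g-1}$ the substitution $x_j\mapsto(-1)^{j-1}x_j$ turns this into (1.1).

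The coordinates of the torus extend to a morphism $Y^\epsilon\to(\mathbb P^1)^n$, and it suffices to show that it is quasi-affine. Choosing signs from the last vertex to the first, we can put any point in a product of charts in which both ends of each edge use the same $B_\pm$. This product is the full preimage of an open subset of $(\mathbb P^1)^n$. It consists of the solutions of
$$u(k_1)m_1\cdots u(k_g)m_g=\epsilon,$$
modulo one copy of $U$ for each chart of type $E_+$. Here the $m_j$ are, in some order and up to $\iota$, the matrices given by points of the $g$ loop charts.

Each copy of $U$ translates the two cyclically adjacent $k_j$ in opposite directions. The number of charts of type $E_-$ is odd, hence positive. So setting $k_j=0$ for every factor of type $E_+$ gives a global slice, which is quasi-affine. ∎

**Example 2.8** (genus two). Near $x=0$ we have $f=\eta\big((1+b^2)^2-\rho^2/(1+\eta\rho b)\big)$. The critical curves $\eta=0$, $\rho=\pm(1+b^2)$ give one nodal rational curve modulo sign. There is another over $x=\infty$, and the two are joined by the closure of $\{p_1=p_2=-1\}$. So the critical locus in the zero fiber is a dumbbell of three rational curves.

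## 3 A field theory with values in sheaves

### 3.1 Exponential sheaves

For a smooth variety $S$ let $\operatorname{Exp}(S)$ be the derived category of mixed Hodge modules on $S\times\mathbb A^1_w$, modulo objects pulled back from $S$. We mostly work with the underlying complex sheaves, and omit Tate twists. We recall the standard formalism, see [FJ], [FSY, Appendix] and [GSc].

The tensor product is convolution in $w$, and $\exp(f)$ is the constant sheaf on the graph of $f$. We write $K^\dagger$ for the Verdier dual and $\overline K$ for the pullback under $w\mapsto-w$. Pure objects are sums of shifts of simple perverse objects. The Fourier–Laplace transform embeds the perverse objects of $\operatorname{Exp}(\mathrm{pt})$ in connections on $\mathbb G_{\mathrm m}$, and the pushforward of $\exp(f)$ to a point has cohomology $\mathrm H^i(S,f)$. For $R\in\operatorname{Exp}(\mathrm{pt})$, Verdier duality reads
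$$\operatorname{Hom}(\mathrm R\Gamma_{\mathrm c}(S,K\otimes\overline{K'}),R)=\operatorname{Hom}(K,K'^\dagger\otimes R).\tag{3.1}$$

Let $\Lambda(K)\subset\mathrm T^*S$ be the closure of the set of $\xi$ such that $\xi-\mathrm dw$ lies in the singular support of $K$ for some $w$. It is empty only for $K=0$, and $\Lambda(\exp f)$ is the graph of $\mathrm df$.

**Definition 3.1.** Let $\pi\colon X\to S$. An object $K\in\operatorname{Exp}(X)$ is *tame over $S$* if $\pi_!K\to\pi_*K$ is an isomorphism, and $\pi_!$ commutes with the vanishing cycles of $K$ along $w+\varphi$ for all local holomorphic functions $\varphi$ on $S$. We require the same for $\pi\times\mathrm{id}$ and every exterior product $K\boxtimes K'$.

Tameness is local on $S$ in the smooth topology. It is stable under composition, exterior products, direct summands, and twists by exponentials of functions on $S$. A tame pushforward preserves purity and commutes with $\dagger$. Since vanishing cycles detect singular support, $\Lambda(\pi_!K)$ lies in the closure of the set of covectors having a pullback in $\Lambda(K)$.

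The following is a variant of the usual gradient criteria for tameness. Here *bounded* means relatively compact.

**Lemma 3.2.** *Let $\pi\colon X\to S$ be a map of smooth quasi-projective varieties, equivariant for a connected linear algebraic group, with moment map $\mu$ on $\mathrm T^*X$. Suppose that every sequence in $\Lambda(K)$ with bounded moment and bounded image in $S$ has bounded image in $X$. Then $K$ is tame over $S$.*

*Proof.* By Sumihiro's theorem and equivariant resolution, $\pi$ factors through an equivariant open immersion $j$ into a smooth variety proper over $S$, with complement a divisor. Let $s$ be a local equation of this divisor. By [Gi, Theorem 3.2], the singular supports of $j_!K$ and $j_*K$ consist of limits of covectors $\theta_i+\varepsilon_i\,\mathrm d\log s$, with $\theta_i$ in the singular support of $K$ and $\varepsilon_i\to0$.

The vector fields of the action pair to bounded functions with $\mathrm d\log s$. So a limit over the boundary with nonzero $\mathrm dw$-component would give a sequence in $\Lambda(K)$ with bounded moment which leaves $X$. Hence $\Lambda(j_!K)$ and $\Lambda(j_*K)$ have no points over the boundary. It follows that $j_!K\cong j_*K$, and that there are no vanishing cycles on the boundary. Now apply proper pushforward. The hypothesis is inherited by $K\boxtimes K'$. ∎

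### 3.2 Convolution

By (2.1) there is a $\mathbb G_{\mathrm a}$-torsor over $B$, with trivializations over $\mathbb G_{\mathrm m}$ and over $G$ that differ by $\chi$. We define $\operatorname{Exp}(B)$ using its total space instead of $B\times\mathbb A^1$. An object $K$ has a pullback $K_N$, equal to $K|_{\mathbb G_{\mathrm m}}\otimes\exp(-\chi)$ over $c\ne0$. It is perverse if $K_N[1]$ is. The stabilizer of $(0,z)\in N$ translates $w$ by $k(1-z^{-2})$, so the stalk there vanishes unless $z=\pm1$.

Over $c\neq0$ the covectors in $\Lambda(K_N)$ have the form $P\,\mathrm dx/x-\mathrm d\chi$. If we write covectors as $\xi\,\mathrm dc+\xi'\mathrm dz$, all of $\Lambda(K_N)$ lies on the smooth hypersurface $\Sigma$ given by $cz\xi'+z-z^{-1}=0$. The *energy*
$$e=P^2-4x^2-4x^{-2}=c^2\xi^2-2(z+z^{-1})\xi+z^2\xi'^2-4c^2$$
is regular on $\Sigma$. The locus $e=\pm8$ is the closure of the graphs of $\mathrm d(\varphi-\chi)$ for the four *phases* $\varphi=\pm2x\pm2/x$. Put
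$$\Lambda_0=\{e=\pm8\}\cup\mathrm T^*_oN.$$
Let $\mathcal C$ consist of the direct summands $K$ of pure objects such that $\Lambda(K_N)\subset\Lambda_0$.

The *relative critical locus* of a model $\mathcal X$ consists of the pairs of a point of $\mathcal X_N$ and a covector on $N$ which pulls back to $\mathrm d(W_{\mathcal X}-\chi)$ there. We call $\mathcal X$ *admissible* if this locus is proper over $\mathrm T^*N$ with image in $\Lambda_0$, and $\exp(W_{\mathcal X}-\chi)$ is tame over $N$. The pushforward of $\exp(W_{\mathcal X}-\chi)[\dim\mathcal X]$ is then a self-dual object $[\mathcal X]\in\mathcal C$.

**Lemma 3.3.** *The model $E$ is admissible.*

*Proof.* Over $N_-$ we have $E_N=\{(c,z,k):p=z+kc\neq0\}$, with function $(p+p^{-1}-z-z^{-1})/c+2c$. Let one torus factor scale $c$, and another scale $p$ and $z$ together. Over a bounded subset of $N$, bounded moment means that $(p-z)/c$ and $(p^{-1}-z^{-1})/c$ are bounded. So $k$ and $p^{\pm1}$ are bounded, and Lemma 3.2 applies.

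Over $N_+$ a double cover of $E_N$ has two charts with coordinates $(\eta,\rho,b)$, glued by $(\eta,\rho,b)\mapsto(\eta b^4,\rho/b^2,1/b)$. On them
$$c=\eta b^2,\qquad z=1+\eta\rho b\neq0,\qquad W_1-\chi=\eta(1+b^4)-\eta\rho^2/z.$$
This cover lies in the locus $z\neq0$ of the canonical bundle of the Hirzebruch surface $\mathbb F_2$. Its complement consists of the fibers over the curve $\rho=\infty$ and over the origins of the two charts. These fibers map to $o$, and the function is linear and nonconstant on each. So they contribute nothing to either pushforward, to the vanishing cycles, or to the relative critical locus, and we may add them.

Now let the two-dimensional torus preserving $\eta\rho b$ act. For $|b|\leq1$ its moments are $\eta-\eta\rho^2/z$ and $-2\eta\rho^2/z$, up to multiples of the bounded function $cb^2$. So $\eta$ and $\eta\rho^2$ are bounded, and Lemma 3.2 applies again.

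A bounded covector on $N$ has bounded moment, so the same estimates show that the relative critical locus is proper. Over $c\ne0$ it is given by $p=\pm1$, with phases $2/x\pm2x$. Over $N_-$ it is the closure of this part, and the rest lies over $o$. ∎

For $K_1,K_2\in\mathcal C$ the objects $q_1^*K_1\otimes q_2^*K_2\otimes\exp(-c_1c_2c_3)$ on the charts glue, by (2.2), to a pure object $L$ on $V$. We define $K_1*K_2=q_{3!}L[1]$.

**Lemma 3.4.** *The object $L_N$ is tame over $N$, and $K_1*K_2\in\mathcal C$. If $\mathcal X$ is admissible, then so is $\mathcal X*E$, and $[\mathcal X*E]=[\mathcal X]*[E]$.*

*Proof.* We treat $N_+$; inverting $x$ and $y$ gives the same formulas for $N_-$. The variety $V_N$ is covered by two copies of $(\mathbb A^2\setminus0)\times N$, which are the loci $x,a\neq\infty$ and $x,a\neq0$. They are exchanged by $(x,a)\mapsto(1/a,1/x)$. On the first, the point of $\mathbb A^2\setminus0$ is the first column $(z_1,x)$ of $m_1$, where $z_1=(a+xz)/y$. Let $\mathbb G_{\mathrm m}^3$ act by scaling $x,a,y$ and fixing $xz/a$.

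*Tameness.* As $(q_1,q_2)$ is smooth, a covector in $\Lambda(L_N)$ comes from two covectors $\theta_1,\theta_2\in\Lambda_0$. Each point of $\Lambda_0$ is a limit of points of $\Sigma$ with $c\neq0$ and $|e|\leq9(|x|+|x|^{-1})$. These satisfy $P=\pm2/x+O(1)$ for bounded $x$, and $P=\pm2x+O(1)$ for bounded $1/x$. So it suffices to test Lemma 3.2 on covectors
$$P_1\,\mathrm dx/x+P_2\,\mathrm da/a-\mathrm d\mathbf Y(x,a,y)-\mathrm d\chi$$
with $P_1,P_2$ of this form. Take a sequence with $(y,z)$ and the moment bounded, and with $(x,a)$ converging in $\mathbb P^1\times\mathbb P^1$. Scaling $y$ has moment
$$\frac x{ay}+\frac a{xy}-xay-\frac y{xa}+\frac{z+z^{-1}}y.$$
If $(x,a)$ tends to $(\infty,0)$ or $(0,\infty)$, then the first or second term is unbounded and dominates, which is impossible. By symmetry we may therefore assume that $x$ and $a$ are bounded. The action $(x,y,z)\mapsto(sx,sy,z/s)$ has moment $P_1-2xay+2z_1/x$. Hence $z_1=\mp1+O(x)$, and $(z_1,x)$ is bounded in $\mathbb A^2\setminus0$, as required.

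*Energy.* Suppose that the covector determined by $\theta_1,\theta_2\in\Sigma$ is the pullback of $\theta_3\in\mathrm T^*N$. We claim that the three energies agree. Over the torus this holds because $(x\partial_x\mathbf Y)^2-4x^2-4x^{-2}$ is symmetric in $x,a,y$.

To see that such points are dense, absorb the three terms of $\mathrm d(c_1c_2c_3)$ into the $\theta_i$. The condition then says that all three come from one element of $\mathfrak{sl}_2^*$, with a prescribed value on each of three conjugates of $\operatorname{Lie}U$. In other words, we have three vectors and a binary quadratic form equal to $1$ on each. This variety is smooth over the space of nonzero forms, with irreducible generic fiber. So it is irreducible, and the claim follows.

Thus $e(\theta_3)=\pm8$ as soon as $\theta_1$ or $\theta_2$ has energy $\pm8$. If both lie over $o$, then so does $\theta_3$. Hence $K_1*K_2\in\mathcal C$.

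*Admissibility.* The map $(\mathcal X*E)_N\to V_N$ is a smooth base change of $\mathcal X\times E\to B\times B$, so tameness and the formula follow by composition. Consider a sequence of relative critical points with $\theta_3$ bounded. It gives relative critical points of $\mathcal X$ and $E$, with covectors $\theta_1,\theta_2\in\Lambda_0$. By the estimate above its image in $V_N$ is bounded. Since $(q_1,q_2)$ is smooth, $\theta_1$ and $\theta_2$ are then bounded. Properness now follows from that for $\mathcal X$ and $E$. ∎

### 3.3 Closing the last half-edge

For $K\in\mathcal C$ let $r(K)$ be the generic rank, with the sign making it nonnegative on perverse objects. Let $r_0(K)$ and $r_\infty(K)$ be the sums of the Euler characteristics of the stalks at $(0,\pm1)$ in $N_+$ and $N_-$ respectively.

**Lemma 3.5.** *For $K\in\mathcal C$ the object $K_N\otimes\exp(-sc)$ on $N_-\times\mathbb A^1_s$ is tame over a point. The functors $K\mapsto K_{\tau_\pm}$ on $\mathcal C$ preserve perversity and purity, and $r_\infty(K)=r(K)$.*

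*Proof.* The component of $\Lambda_0$ with phase $2\epsilon/c+2\epsilon'c$ has coordinates $(c,\kappa)$, where
$$z=\epsilon+c\kappa,\qquad\xi=\kappa^2/z+2\epsilon',\qquad z\xi'=-\kappa(z+\epsilon)/z.$$
We act by translating $c$ and $s$, and by scaling $z$ and $s$. Bounded moment means that $\xi-s$, $c$, $z\xi'$ and $sc$ are bounded. The equation of $\Sigma$ then bounds $z^{\pm1}$. As $c\xi$ is bounded, so is $c\kappa^2=\kappa(z-\epsilon)$. Since $\kappa(z+\epsilon)$ is bounded too, so are $\kappa$, $\xi$ and $s$. Lemma 3.2 gives tameness.

Integrating over $s$ first shows that the pushforward is $(K_{\tau_+}\oplus K_{\tau_-})[-2]$. This gives purity, and perversity follows from Artin vanishing. After the twist by $-sc$, each of the four components meets the zero section once and transversally, at $c=\kappa=0$, $s=2\epsilon'$. So the total rank of the vanishing cycles is the sum of the four multiplicities, which is $r(K)$. ∎

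*Proof of Theorem A.* Part (1) is Proposition 2.7. By Lemmas 3.3–3.5, the function $W_g-\chi-sc$ on $(E_g)_{N_-}\times\mathbb A^1_s$ is tame. Its critical locus is proper over four points of $\mathrm T^*N$, hence compact.

We now use dimensional reduction. Suppose a function on an $\mathbb A^1$-bundle is affine-linear on the fibers, with slope cutting out a smooth divisor. Then its critical locus, its vanishing cycles and both twisted cohomologies are those of the induced function on that divisor, up to a shift by two.

Apply this first to $s$, which gives the smooth divisor $c=0$. Then apply it to the free action of the stabilizer of $(0,z)$, with slope $1-z^{-2}$, which gives $Y^+\sqcup Y^-$. This proves (2). It also shows that the four terms of
$$\mathrm R\Gamma_{\mathrm c}(\phi_{f-\lambda}\mathbb C)\to\phi_\lambda\mathrm Rf_!\mathbb C\to\phi_\lambda\mathrm Rf_*\mathbb C\to\mathrm R\Gamma(\phi_{f-\lambda}\mathbb C)$$
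have the same graded dimension on $Y^+\sqcup Y^-$. The composite is an isomorphism by (2), so each map is. This proves (3). ∎

## 4 Computing the Gauss–Manin connection

Let $\delta\in\mathcal C$ be the perverse object for which $\delta_N$ is the skyscraper at $o$ in degree one. The charts of $V$ show that $K*\delta=K$.

**Lemma 4.1.** *We have $[E]=\mathcal B\oplus\delta[1]\oplus\delta[-1]$, where $\mathcal B$ is simple, perverse and self-dual. It has generic rank two, with phases $2/x\pm2x$. Its stalks over $x=0$ vanish, and $\mathcal B_{\tau_\pm}=Q_1$.*

*Proof.* Over $\mathbb G_{\mathrm m}$ the object $[E]$ is the Bessel sheaf, represented by the rank one local system of $\sqrt{(w-2/x)^2-4x^2}$. Let $\mathcal B$ be its intermediate extension. As $[E]\in\mathcal C$, all other summands are supported at $o$. The fiber of $E_N$ over $\tau_\pm$ is $\mathbb A^1$ with the zero function, and the fiber over $(0,-1)\in N_+$ is empty.

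The fiber over $o$ consists of an open copy of $\mathbb A^1\times\mathbb G_{\mathrm m}$ with the zero function, and two copies with the function $\eta(1-\rho^2)$. Each of the latter contributes $\mathrm H^\bullet_{\mathrm c}(\mathbb A^1)$. So $[E]_o$ has ranks $1+d$, $d$, $1$ in degrees $0,1,2$ for some $d\leq1$, and its degree one part has weight two.

The stalk of $\mathcal B$ lies in degrees $\leq0$, and a summand supported at $o$ would have weight three in degree one. So $d=0$. Degree two gives one summand $\delta[-1]$, and duality gives one summand $\delta[1]$. Nothing is left for $\mathcal B_o$. ∎

Put $\mathsf A(K)=K*\mathcal B$, so that $\mathsf A\delta=\mathcal B$. By Lemma 4.1, adding a handle sends $K$ to $\mathsf AK\oplus K[1]\oplus K[-1]$.

**Proposition 4.2.** *Let $K,K'\in\mathcal C$ be simple and perverse. Then:*

1. *$\mathsf AK$ is perverse;*
2. *$r(\mathsf AK)=4r(K)-2r_0(K)$ and $r_0(\mathsf AK)=2r(K)$;*
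3. *the multiplicities $[\mathsf AK:K']$ and $[\mathsf AK':K]$ are equal.*

*Proof.* The fiber of $V_N$ over $(0,\epsilon)\in N_\pm$ is a $U$-torsor over $B$. So the stalk of $\mathsf AK$ there is
$$\mathrm R\Gamma_{\mathrm c}(B,K\otimes\sigma^*\mathcal B)[-1],\tag{4.1}$$
where the automorphism $\sigma$ extends $x\mapsto-\epsilon x^{\pm1}$.

(1) By (3.1) this stalk lies in degrees $\leq1$. Degree one occurs only if $K$ is a summand of $\overline{\sigma^*\mathcal B}\otimes R$ for a simple perverse $R\in\operatorname{Exp}(\mathrm{pt})$. At $\tau_\pm$ this would give $r(K)>0$ and $r_\infty(K)=0$, contradicting Lemma 3.5.

So $(\mathsf AK)_{\tau_\pm}$ lies in degrees $\leq0$. By Lemma 3.5 a summand of $\mathsf AK$ in positive perverse degree has generic rank zero, so it is supported at $o$. Its stalk would then lie in degree $\geq2$, which is impossible. Negative perverse degrees are excluded because $(\mathsf AK)^\dagger=\mathsf A(K^\dagger)$.

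(2) We take Euler characteristics in (4.1) and sum over $\epsilon=\pm1$. Over $\mathbb G_{\mathrm m}$ they depend only on characteristic cycles, so we may replace $K$ and $\mathcal B$ by sums of exponentials of their phases. The two objects $\sigma^*\mathcal B$ together have each of the four phases once. The Euler characteristic of $\exp(Ax+A'/x)$ is minus the number of nonzero elements among $A,A'$. Hence $\mathbb G_{\mathrm m}$ contributes $4r(K)$.

The boundary contributes only where $\sigma(x)=\infty$. This gives
$$r_\infty(\mathsf AK)=4r(K)-2r_0(K),\qquad r_0(\mathsf AK)=4r(K)-2r_\infty(K),$$
and we use $r_\infty=r$.

(3) The involution $(x,a,y)\mapsto(y,-a,x)$ extends to $V$. It exchanges $m_1$ and $m_3$, and replaces $m_2$ by $m_2^{-1}$ over $B_+$ and by $\iota(m_2^{-1})$ over $B_-$. It changes the sign of $c_1c_2c_3$, and it sends $\mathcal B$ to $\overline{\mathcal B}$ because $W_1$ is odd. Hence $\mathrm R\Gamma_{\mathrm c}(B,\mathsf AK\otimes\overline{K'})$ and $\mathrm R\Gamma_{\mathrm c}(B,\mathsf AK'\otimes\overline K)$ differ by $w\mapsto-w$. By (3.1),
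$$[\mathsf AK:K'^\dagger]=[\mathsf AK':K^\dagger]=[\mathsf A(K'^\dagger):K].\qquad∎$$

Define classes in the Grothendieck group by $S_0=\delta$, $S_1=\mathcal B$ and $S_{m+1}=\mathsf AS_m-S_{m-1}$.

**Lemma 4.3.** *Each $S_m$ is the class of a semisimple perverse object, of generic rank $2\binom{m+2}3$.*

*Proof.* Let $d=r-r_0$. Proposition 4.2(2) says that $d(\mathsf AK)=2d(K)$ and $r(\mathsf AK)=2r(K)+2d(K)$. As $d(\delta)=1$ and $r(\delta)=0$, we get $d(S_m)=m+1$ and the stated rank. In particular $S_m\neq0$.

Effectivity follows from a classical argument with Coxeter transformations. Take two copies of the set of simple perverse objects in $\mathcal C$, and join $K$ in one copy to $K'$ in the other by $[\mathsf AK:K']$ edges. By Proposition 4.2(3) this is a locally finite graph. Starting from the simple root $(\delta,0)$ and reflecting alternately in the two copies, we obtain $(S_0,S_1)$, $(S_2,S_1)$, $(S_2,S_3)$, and so on. These are real roots of finite subgraphs, so in each all coefficients have the same sign. As $S_m$ is effective and nonzero, $S_{m+1}$ is effective. ∎

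**A symmetry.** Conjugate by $\operatorname{diag}(1,\sqrt{-1})$ on both $B_\pm$, and in addition multiply by $-1$ on $B_-$. This automorphism extends $x\mapsto\sqrt{-1}\,x$ and lifts to $V$. It multiplies $\chi$, $c_1c_2c_3$ and (after $p\mapsto-p$) $W_1$ by $-\sqrt{-1}$. It fixes $o$ and exchanges $\tau_+$ with $\tau_-$.

So the two stalks $(S_m)_{\tau_\pm}$ differ by a substitution $t\mapsto\pm\sqrt{-1}\,t$, and both have rank $\binom{m+2}3$. We write $Z_m^{(k)}$ for the stalk at $\tau_\epsilon$ with $\epsilon=(-1)^{m+k-1}$.

Let $\Lambda_0^k$ be the primitive part of $\bigwedge^k\mathrm H^3(M)$, and $\Lambda^k_{0,j}$ its part with $q-p=j$. Recall that $\mathrm H^3(M)=\mathrm H^{2,1}\oplus\mathrm H^{1,2}$, with both summands of dimension $g$.

**Proposition 4.4.** *We have $\mathrm H^{n+j}(Y,f)\cong\bigoplus_{k=0}^{g-1}\Lambda^k_{0,j}\otimes Z^{(k)}_{g-k}$.*

*Proof.* By Theorem A, the stalk of $[E_g]$ at $\tau_\epsilon$ for $\epsilon=(-1)^{g-1}$ is $\mathrm H^\bullet(Y,f)[n]$. Writing $v$ for the shift, we have $[E_g]=(\mathsf A+v+v^{-1})^g\delta$. Substitute $\mathsf A=s+s^{-1}$, so that $S_m$ becomes $s^m+s^{m-2}+\dots+s^{-m}$. In
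$$(s+s^{-1}+v+v^{-1})^g=s^{-g}(1+sv)^g(1+s/v)^g$$
the coefficient of $v^jS_{g-k}$ is $\dim\Lambda^k_{0,j}$. ∎

## 5 The quantum connection

Write $M_g$ for $M$, with $M_1$ a point. The ring $\mathrm H^\bullet(M_g)$ is generated by $\alpha=\mathrm c_1/2$, a class $\beta\in\mathrm H^4$, and a symplectic basis $\psi_i$ of $\mathrm H^3$. Its invariant subring $\mathrm H_I(M_g)$ is generated by $\alpha$, $\beta$ and $\gamma=-2\sum\psi_i\psi_{i+g}$. We give these degrees $1,2,3$. The monomials $\alpha^a\beta^b\gamma^c$ with $a+b+c<g$ form a basis, and multiplication gives
$$\mathrm H^\bullet(M_g)=\bigoplus_{k=0}^{g-1}\Lambda_0^k\otimes\mathrm H_I(M_{g-k}),\tag{5.1}$$
see [Mu, §2].

### 5.1 Reduction to the invariant part

**Proposition 5.1.** *We have $Q(M_g)_j\cong\bigoplus_k\Lambda^k_{0,j}\otimes Q_{g-k}(\sqrt{-1}^{\,k}t)$.*

*Proof.* View $M_g$ as the space of solutions of $\prod[A_i,B_i]=-1$ in $\mathrm{SU}(2)$, up to conjugation. The locus $L=\{A_g=1\}$ is Poincaré dual to $\pm\psi_g$ [Th]. It is a monotone Lagrangian correspondence from $M_{g-1}$ to $M_g$ [WW], and it is the unit sphere bundle of $\mathbb R\oplus\mathrm{ad}$ over $M_{g-1}$. So it is simply connected, its minimal Maslov number is four, and $\mathrm w_2(L)$ is the pullback of $\alpha$ from $M_{g-1}$.

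The fundamental class of a closed monotone spin Lagrangian with minimal Maslov number greater than two is killed by $\mathrm c_1\star$ [BM, Proposition 2.4.A]. For a relative spin structure with background class $b$ the same holds once curves in class $d$ are weighted by $(-1)^{b\cdot d}$, by the orientation rules of [FOOO, Chapter 8].

Hence the correspondence $[L]$ intertwines $\mathrm c_1\star$ on $M_{g-1}$ at $-t^2$ with $\mathrm c_1\star$ on $M_g$ at $t^2$. It sends a polynomial in the tautological classes to $\pm\psi_g$ times the same polynomial. Iterating $k$ times identifies $Q_{g-k}(\sqrt{-1}^{\,k}t)$ with the subspace $\psi_{g-k+1}\cdots\psi_g\otimes\mathrm H_I(M_{g-k})$ of (5.1). The result follows by $\mathrm{Sp}(2g)$-equivariance. ∎

### 5.2 Purity

The fibers of a perverse object of $\operatorname{Exp}(\mathrm{pt})$ carry the irregular Hodge filtration, for which morphisms are strict [FSY, Appendix].

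**Proposition 5.2.** *The connection $Q_g$ embeds in a pure perverse object of $\operatorname{Exp}(\mathrm{pt})$. On every fiber the irregular Hodge filtration induces the filtration by degree, up to a shift.*

*Proof.* We may take $C$ hyperelliptic. With $r=g-1$, the variety $M$ is then the zero locus of a section of $(\operatorname{Sym}^2\mathcal U^\vee)^{\oplus2}$ on $\operatorname{Gr}(r,2g+2)$ [DR], and the ambient classes form $\mathrm H_I(M)$ [ST]. Let $h_i$ be the Chern roots of $\mathcal U^\vee$, and $L_l=\sum_id_{il}h_i$ those of this bundle, so that $\sum_ld_{il}=2g$. Put $\mathrm{eu}=\prod L_l$ and $\Delta=\prod_{i<j}(h_i-h_j)$.

*A toric model.* For $q\in\mathbb G_{\mathrm m}^r$ consider
$$\Phi=\sum x_{ia}+\sum y_l\quad\text{on}\quad T_q=\Big\{\prod_{a=1}^{2g+2}x_{ia}=q_i\prod_ly_l^{d_{il}}\text{ for all }i\Big\}.$$
The exponents of $\Phi$ are the rays of the fan of $\bigoplus\mathcal O(-L_l)$ over $(\mathbb P^{2g+1})^r$, whose first Chern class $2\sum h_i$ is ample. So the facets of its Newton polytope not containing the origin are $(2g+2)^r$ unimodular simplices, and $\Phi$ is nondegenerate.

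By [AS] the top twisted cohomology $\mathcal H$ of $(T_q,\Phi)$ has rank $(2g+2)^r$. By [Yu] its irregular Hodge filtration is the Newton filtration, whose steps are spanned by the forms $\mathbf m\,\omega$ with $\mathbf m$ a monomial in $x,y$ of degree at most $k$.

Let $\nabla_i$ be the Gauss–Manin derivative along $q_i\partial_{q_i}$. Multiplying $\mathbf m\,\omega$ by $x_{ia}$ or $y_l$ amounts to applying $\nabla_i$ or $-L_l(\nabla)$ respectively, minus the exponent of that variable in $\mathbf m$. So the filtration is the order filtration generated by $\omega$, and
$$\nabla_i^{2g+2}\omega=q_i\prod_l\prod_{k=0}^{d_{il}-1}(L_l(\nabla)+k)\,\omega.$$
Comparing ranks, these are all the relations, and $\operatorname{gr}\mathcal H$ has fiber $\mathbb C[h]/(h_i^{2g+2})$. A fundamental solution with values in this ring sends $\omega$ to
$$I=\sum_{d\in\mathbb N^r}q^{h+d}\frac{\prod_l\prod_{k=0}^{L_l(d)-1}(L_l+k)}{\prod_i\prod_{k=1}^{d_i}(h_i+k)^{2g+2}}.$$

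*Comparison with $M$.* Write $\mathrm{eu}(\nabla)I=\mathrm{eu}(h)I'$, where the products in the numerator of $I'$ run from $1$ to $L_l(d)$. Restrict to $q_i=(-1)^{r-1}t^2$. After rescaling all coordinates, $\mathcal H$ becomes the Gauss–Manin connection of $\Phi$ on a fixed torus.

The abelian/non-abelian correspondence [BCK, CK, We] says the following. Up to a constant invertible factor, the fundamental solution of $Q_g$ sends the classes of degree $\leq k$ onto the $\mathbb C[t^{\pm1}]$-span of the series $(b\Delta)(\nabla)I'/\Delta(h)$, with $b$ symmetric of degree $\leq k$. The series for $b$ corresponds to $b(h)$ plus classes of lower degree.

By Martin's integration formula [Ma] and Poincaré duality on $\mathrm H_I(M)$, multiplication by $\mathrm{eu}\cdot\Delta$ is a well-defined injection $\mathrm H_I(M)\to\mathbb C[h]/(h_i^{2g+2})$. Hence $Q_g$ embeds in $\mathcal H$ as the span of the classes $(b\,\Delta\,\mathrm{eu})(\nabla)\omega$, strictly for the filtrations.

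*Purity.* Let $X$ be a toric resolution of the closure of $T_q$ in affine space. The moments of $\mathrm d\Phi$ are $x_{ia}-x_{i1}$ and $y_l+\sum_id_{il}x_{i1}$. If they are bounded, then so are all coordinates, because $2g+2>2g$. By Lemma 3.2 the twisted cohomology of $X$ is pure.

The classes spanning $Q_g$ are combinations of forms $\mathbf m\,\omega$ with $\mathbf m$ divisible by $\prod y_l$. This product vanishes on the whole toric boundary, so these forms are regular on $X$. Thus $Q_g$ lies in the image of the cohomology of $X$. ∎

### 5.3 Muñoz's ring

Define $\zeta_0=1$, $\zeta_s=0$ for $s<0$, and
$$\zeta_{s+1}=\alpha\zeta_s+s^2(\beta+(-1)^s8)\zeta_{s-1}+2s(s-1)\gamma\zeta_{s-2}.$$
Let $J_g=(\zeta_s:s\geq g)$ and $R_g=\mathbb C[\alpha,\beta,\gamma]/J_g$. For $g\geq3$, Muñoz's theorem [Mu, Theorem 20] identifies $R_g$ with the invariant quantum cohomology at $t^2=(-1)^g$. It has the same monomial basis as $\mathrm H_I(M_g)$, compatibly with the filtration by degree. In particular multiplication by $\gamma$ is an injection $R_{g-1}\to R_g$.

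**The ring modulo $\gamma$.** Modulo $\gamma$, the quotient $J_s/J_{s+1}$ has dimension $s+1$. It is generated by $\zeta_s$ and killed by $\beta-(-1)^s8$. On the line $\beta=(-1)^s8$ we have $\zeta_{s+1}=(\alpha^2+(-1)^s16s^2)\zeta_{s-1}$ for $s\geq1$, so $\zeta_{s+1}$ has $s+1$ simple roots there. Hence $J_s/J_{s+1}$ is the coordinate ring of these points.

It follows that $R_g$ is supported at the points of *level* $r=0,\dots,g-1$, given by
$$\alpha=\lambda,\qquad\lambda^2=-(-1)^r16r^2,\qquad\beta=(-1)^r8,\qquad\gamma=0.$$
They are separated by $\alpha$. Put $\varepsilon=\beta-(-1)^r8$ and $\ell=\lceil(g-r)/2\rceil$. The local ring of $R_g/(\gamma)$ at a point of level $r$ is $\mathbb C[\varepsilon]/(\varepsilon^\ell)$.

**Lemma 5.3.** *The local ring of $R_g$ at a point of level $r$ is generated over $\mathbb C[\alpha]$ by $1,\beta,\dots,\beta^{\ell-1}$. At level zero, $(\alpha)=(\gamma)$.*

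*Proof.* We work in the local ring modulo $\alpha-\lambda$, with maximal ideal $\mathfrak m=(\varepsilon,\gamma)$. Let $\kappa=(-1)^r16$. For $s\equiv r\bmod2$ put $w_s=(s+1)^2\varepsilon\zeta_s+2s(s+1)\gamma\zeta_{s-1}$. The recursion gives $\zeta_{s+2}=\lambda\zeta_{s+1}+w_s$ and
$$\zeta_{s+3}=\big(\kappa((s+2)^2-r^2)+(s+2)^2\varepsilon\big)\zeta_{s+1}+\lambda w_s+2(s+1)(s+2)\gamma\zeta_s.\tag{5.2}$$
For $s\geq r$ the coefficient of $\zeta_{s+1}$ is a unit. Since $\zeta_s=0$ for large $s$, descending induction shows that the ideals $I_i=(\zeta_s:s\geq r-1+2i)$ satisfy $I_{i+1}\subset\mathfrak mI_i$. So $I_i\subset\mathfrak m^i$.

If $r=0$, then $4\gamma=\zeta_3\in\mathfrak m^2$, so the quotient is generated by $\varepsilon$. The automorphism $(\alpha,\gamma)\mapsto(-\alpha,-\gamma)$ then forces $\gamma=0$ in it. In the same way $\alpha=0$ modulo $\gamma$. This proves both claims at level zero.

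If $r\geq1$, then $\zeta_{r-1}$ is a unit and $\zeta_r\equiv\lambda\zeta_{r-1}$ modulo $\mathfrak m$. Let $D=\lambda(\lambda\varepsilon+4\gamma)/(4\kappa)$. Taking $s=r-2$ and $s=r$ in (5.2) gives, modulo $\mathfrak m^2$,
$$\zeta_{r+1}\equiv(r^2\varepsilon-(r-1)D)\zeta_{r-1},\qquad\zeta_{r+1}\equiv-(r+1)D\zeta_{r-1}.$$
For $r=1$ the first congruence is $\zeta_2=\varepsilon$. For $r\geq2$ it uses $4\kappa(r-1)\zeta_{r-2}\equiv-\lambda\zeta_{r-1}$ modulo $\mathfrak m$. Comparing the two gives $\gamma\equiv\lambda\varepsilon/4$ modulo $\mathfrak m^2$, so $\mathfrak m=(\varepsilon)$.

For $s=r+2i$ we now have, modulo $\mathfrak m^{i+2}$,
$$w_s\equiv\varepsilon\Big((s+1)^2\zeta_s+\tbinom{s+1}2\lambda\zeta_{s-1}\Big),\qquad\lambda\zeta_{s+1}\equiv\frac{r^2}{(s+2)^2-r^2}\Big(w_s+\tbinom{s+2}2\varepsilon\zeta_s\Big).$$
All coefficients are positive. By induction $\lambda\zeta_{r-1+2i}$ and $\zeta_{r+2i}$ are positive multiples of $\varepsilon^i\zeta_r$ modulo $\mathfrak m^{i+1}$. As $\zeta_{r+2\ell}=0$, we get $\mathfrak m^\ell=0$. ∎

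**Proposition 5.4.** *A linear idempotent $\psi$ of $R_g$ which commutes with $\alpha$ and preserves the filtration is $0$ or $1$.*

*Proof.* We begin with an interpolation statement. For $r_1\geq1$ let $Z(g)$ be the part of $\operatorname{Spec}R_g/(\gamma)$ of level $\geq r_1$. Then
$$\text{a polynomial in $\alpha,\beta$ of degree $<g-r_1$ which vanishes on $Z(g)$ is zero.}\tag{5.3}$$
Indeed, the line $\beta=(-1)^{g-1}8$ contains at least $g-r_1$ points of $Z(g)$, so its equation divides the polynomial. The quotient vanishes on $Z(g-1)$, and we use induction.

Replacing $\psi$ by $1-\psi$ if necessary, we have $\psi(1)=0$. Suppose $\psi\neq0$. By Lemma 5.3 there is a least $j\geq1$ with $x=\psi(\beta^j)\neq0$, and $2j\leq g-1$. The element $x$ has degree $\leq2j$. Since $\psi$ preserves the local factors, Lemma 5.3 shows that $x$ vanishes in those of level $\geq r_1:=g-2j$.

Moreover $x$ vanishes at the point of level zero. In that local ring $\alpha^{g-1}$ spans the one-dimensional ideal $(\gamma^{g-1})$, and it is killed by $\psi$. If $x$ were a unit, then $\alpha^{g-1}x$ would be a nonzero element of this ideal fixed by $\psi$.

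Using the monomial basis, write $x=\gamma^cy$, where $y$ reduces modulo $\gamma$ to a nonzero polynomial $\bar y$ of degree $\leq2j-3c$. As $\gamma^c\colon R_{g-c}\to R_g$ is injective, $\bar y$ vanishes on $Z(g-c)$. For $c\geq1$ this contradicts (5.3).

For $c=0$ the polynomial $\bar y$ vanishes at $2j+1$ points of the line $\beta=8$ and at $2j$ points of the line $\beta=-8$. So it is divisible by $\beta-8$, and then by $\beta+8$. The quotient has degree $\leq2j-4$ and vanishes on $Z(g-2)$, again contradicting (5.3). ∎

*Proof of Theorem C.* By Proposition 5.2 the connection $Q_g$ is semisimple. Its monodromy at $t=0$ is conjugate to $\exp(-2\pi\sqrt{-1}\,\mathrm c_1\cup)$, and has exactly one Jordan block of size $n+1$. For $g=2$ this finishes the proof.

In general it gives a simple summand of multiplicity one. Let $\phi$ be the projector onto it. It is the restriction of an isotypic projector of a pure Hodge module, so it preserves the filtration by degree.

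As the residue is nilpotent, $\phi$ is a polynomial in $t^2$. Write $\phi=\sum t^{2d}\phi_{d,i}$ with $\phi_{d,i}$ of degree $i\leq0$, and give this term weight $2d+i$. The operator $\mathrm c_1\star$ has weight one. So the equation
$$t\partial_t\phi+[\mathrm c_1\star,\phi]=0$$
shows that the part $\psi$ of $\phi$ of highest weight commutes with $\mathrm c_1\star$.

The term $t^{2d}\phi_{d,i}$ of $\psi$ of lowest order in $t$ commutes with $\mathrm c_1\cup$, so $i=0$ by hard Lefschetz. The degree zero part of the equation gives $2d\,\phi_{d,0}=-[\mathrm c_1\cup,\phi_{d,-1}]$. In degree zero the kernel and image of $\operatorname{ad}(\mathrm c_1\cup)$ meet trivially, so $d=0$.

Thus $\psi$ has weight zero, and it is an idempotent with the same trace as $\phi$. Setting $t^2=(-1)^g$ and applying Proposition 5.4, we get $\phi=1$. ∎

## 6 Applications to mirror symmetry

*Proof of Theorem B.* We show by induction that $Z_g^{(0)}\cong Q_g$. For $g=1$ this is Lemma 4.1.

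By Theorem A the form $\omega$ defines a section of $\mathrm H^n(Y,f)$. Integration over the compact torus in $T\subset Y$ is a solution of this connection, and by Theorem 1.1 it sends $\omega$ to a nonzero multiple of the quantum period. So the differential module generated by the quantum period is a subquotient of $\mathrm H^n(Y,f)$. By Theorem C this module is $Q_g$.

By induction, all summands of $\mathrm H^n(Y,f)$ in Proposition 4.4 other than $Z_g^{(0)}$ have smaller rank. Hence $Q_g$ is a subquotient of $Z_g^{(0)}$, and the two have the same rank. So they are isomorphic. It follows that $Z_m^{(k)}\cong Q_m(\sqrt{-1}^{\,k}t)$ for all $m$ and $k$, and Propositions 4.4 and 5.1 give the isomorphism of connections.

For the Hodge numbers we first check that $S_m$ is simple. By Proposition 4.2(3) and the Clebsch–Gordan rule,
$$\dim\operatorname{End}(S_m)=\sum_{i=0}^m[S_{2i}:\delta].$$
Taking $m=1$ gives $[S_2:\delta]=0$. If $\delta$ occurred in $S_m$ with $m>2$, then $\mathcal B$ would occur in $S_{m-1}\oplus S_{m+1}$. Taking stalks, $Q_1$ would occur in $Q_{m\pm1}$, contradicting Theorem C.

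So the $S_m$ are absolutely simple, of distinct ranks. By induction they are rational Hodge modules, and $\mathsf AS_m\cong S_{m+1}\oplus S_{m-1}$ up to Tate twists. Therefore each summand $Z^{(k)}_{g-k}$ in Proposition 4.4 is a rational pure object of weight $n+j$.

The Hodge filtration of a simple module is unique up to shift. By Proposition 5.2 the irregular Hodge numbers of this summand are thus the Betti numbers of $\mathrm H_I(M_{g-k})$, and Hodge symmetry centers them at $(n+j)/2$. The numbers $\mathrm h^{p,q}$ of the corresponding summand of (5.1) are the same Betti numbers, centered at $q=(n+j)/2$. ∎

**Critical value decomposition.** In [BGM3] the critical values of a graph potential are matched with the eigenvalues of $\mathrm c_1\star$. On $Y$ the match extends to the eigenspaces. Below, vanishing cycles are normalized to preserve perversity.

**Corollary 6.1.** *For all $\lambda$ and $j$, the dimension of $\mathbb H^j(Y,\phi_{f-\lambda}\mathbb C[n])$ equals that of the generalized $\lambda$-eigenspace of $\mathrm c_1\star$ at $t=1$ on $\bigoplus_{q-p=j}\mathrm H^{p,q}(M)$.*

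*Proof.* By Theorem A(3) and stationary phase, the first number is the multiplicity of the exponential factor $\mathrm e^{\lambda t}$ in $\mathrm H^{n+j}(Y,f)$ at $t=\infty$. The second is its multiplicity in $Q(M)_j$. Now apply Theorem B. ∎

## References

[AS] A. Adolphson, S. Sperber, *On twisted de Rham cohomology*, Nagoya Math. J. 146 (1997).

[BCK] A. Bertram, I. Ciocan-Fontanine, B. Kim, *Gromov–Witten invariants for abelian and nonabelian quotients*, J. Algebraic Geom. 17 (2008).

[BGM1] P. Belmans, S. Galkin, S. Mukhopadhyay, *Graph potentials and topological quantum field theories*, arXiv:2205.07244.

[BGM2] P. Belmans, S. Galkin, S. Mukhopadhyay, *Graph potentials and symplectic geometry of moduli spaces of vector bundles*, arXiv:2206.11584.

[BGM3] P. Belmans, S. Galkin, S. Mukhopadhyay, *Decompositions of moduli spaces of vector bundles and graph potentials*, Forum Math. Sigma 11 (2023).

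[BM] P. Biran, C. Membrez, *The Lagrangian cubic equation*, arXiv:1406.6004.

[CK] I. Ciocan-Fontanine, B. Kim, *Big I-functions*, Adv. Stud. Pure Math. 69 (2016).

[CP] I. Cheltsov, V. Przyjalkowski, *Katzarkov–Kontsevich–Pantev conjecture for Fano threefolds*, arXiv:1809.09218.

[DR] U. Desale, S. Ramanan, *Classification of vector bundles of rank 2 on hyperelliptic curves*, Invent. Math. 38 (1976).

[FJ] J. Fresán, P. Jossen, *Exponential motives*, book manuscript.

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian intersection Floer theory: anomaly and obstruction*, AMS/IP, 2009.

[FSY] J. Fresán, C. Sabbah, J.-D. Yu, *Hodge theory of Kloosterman connections*, Duke Math. J. 171 (2022).

[Gi] V. Ginsburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).

[GS] A. Goncharov, L. Shen, *Geometry of canonical bases and mirror symmetry*, Invent. Math. 202 (2015).

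[GSc] S. Guillermou, P. Schapira, *Microlocal theory of sheaves and Tamarkin's non displaceability theorem*, in *Homological mirror symmetry and tropical geometry*, Springer, 2014.

[KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Bogomolov–Tian–Todorov theorems for Landau–Ginzburg models*, J. Differential Geom. 105 (2017).

[KO] M. Kontsevich, A. Odesskii, *Multiplication kernels*, Lett. Math. Phys. 111 (2021).

[LT] T. Lam, N. Templier, *The mirror conjecture for minuscule flag varieties*, Duke Math. J. 173 (2024).

[Ma] S. Martin, *Symplectic quotients by a nonabelian group and by its maximal torus*, arXiv:math/0001002.

[MR] B. Marsh, K. Rietsch, *The B-model connection and mirror symmetry for Grassmannians*, Adv. Math. 366 (2020).

[Mu] V. Muñoz, *Quantum cohomology of the moduli space of stable bundles over a Riemann surface*, Duke Math. J. 98 (1999).

[ST] B. Siebert, G. Tian, *Recursive relations for the cohomology ring of moduli spaces of stable bundles*, Turkish J. Math. 19 (1995).

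[Te] C. Teleman, *Gauge theory and mirror symmetry*, Proceedings of the ICM, 2014.

[Th] M. Thaddeus, *Conformal field theory and the cohomology of the moduli space of stable bundles*, J. Differential Geom. 35 (1992).

[We] R. Webb, *The abelian-nonabelian correspondence for I-functions*, arXiv:1804.07786.

[WW] K. Wehrheim, C. Woodward, *Floer field theory for coprime rank and degree*, Indiana Univ. Math. J. 69 (2020).

[Yu] J.-D. Yu, *Irregular Hodge filtration on twisted de Rham cohomology*, Manuscripta Math. 144 (2014).
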